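# Lagrangian chaos and mixing for the 2D Navier–Stokes equations with walls and spatially localized white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional Navier–Stokes equations, at any viscosity, in a no-slip domain or on the torus. The force is white in time and may be supported in an arbitrarily small disc. We prove that the stationary measure is unique and exponentially attracting, that the Lagrangian flow has a positive Lyapunov exponent, and that passive scalars are mixed. Scalar mixing is almost surely exponential on the torus, and is not exponential in the presence of walls.

## 1. Introduction

Let $D$ be $\mathbb T^2$ or a bounded connected planar domain with smooth boundary. For $\nu>0$ consider

$$du+(u\cdot\nabla u-\nu\Delta u+\nabla p)\,dt=\sum_{j\ge1}g_j\,d\beta_j,\qquad \operatorname{div}u=0,\qquad u|_{\partial D}=0.\tag{1}$$

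On the torus, the boundary condition is replaced by $\int u=0$. The $\beta_j$ are independent Brownian motions. We make the following assumption.

**(N)** $g_j=\nabla^\perp s_j$, where the $s_j$ are supported in a fixed compact subset of $D$ and $\sum_j\|s_j\|_{H^m}^2<\infty$ for all $m$. There is an open disc $\omega\Subset D$ such that every distribution annihilating all the $s_j$ vanishes on $\omega$.

For example, take any disc $\omega\Subset D$ and a dense sequence in $C_c^\infty(\omega)$, and multiply its terms by sufficiently small nonzero constants. The force then vanishes outside $\omega$, even after Leray projection, and can be arbitrarily weak.

Let $H\subset L^2$ and $V\subset H^1$ be the usual solenoidal spaces, and let $X=V\cap H^{9/4}$. Let $\varphi^t$ be the flow of $u$. A passive scalar is $\theta_t=\theta_0\circ(\varphi^t)^{-1}$, always with $\int\theta_0=0$. We write $\|\cdot\|_{-1}$ for the norm dual to $H^1(D)$, and Leb for normalized area.

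**Theorem 1.** *Assume (N).*

**(a)** *Equation (1) has a unique stationary measure $\mu$. There are $C,c>0$ such that, for all $u_0\in H$ and all bounded Lipschitz $f:H\to\mathbb R$,*
$$|\mathbb Ef(u(t))-\mu(f)|\le Ce^{-ct}(1+\|u_0\|_H)(\|f\|_\infty+\operatorname{Lip}f).$$

**(b)** *For each $k$, the chain $(u(n),\varphi^n(x_1),\dots,\varphi^n(x_k))$ is mixing for $\mu\otimes\mathrm{Leb}^k$. For every $u_0\in X$ and $\theta_0\in L^2$, we have $\mathbb E\|\theta_t\|_{-1}^2\to0$.*

**(c)** *There is a constant $\lambda>0$ such that, for every $u_0\in X$, almost surely,*
$$\lim_{t\to\infty}t^{-1}\log|\nabla\varphi^t(x)|=\lambda\quad\text{for a.e. }x\in D.$$

**(d)** *If $D=\mathbb T^2$, there is a constant $\gamma>0$ such that, for every $u_0\in X$, some almost surely finite $K$ satisfies*
$$\|\theta_t\|_{-1}\le Ke^{-\gamma t}\|\theta_0\|_{H^1}\quad\text{for all }t\ge0\text{ and all }\theta_0\in H^1.$$

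**(e)** *If $\partial D\ne\emptyset$, $u_0\in X$, and $\theta_0=1$ near $\partial D$, then $t^{-1}\log\|\theta_t\|_{-1}\to0$ almost surely.*

### Previous results and what is new

*The velocity.* Hairer and Mattingly [HM] proved unique ergodicity on $\mathbb T^2$ for white noise acting on a few Fourier modes. Shirikyan [S] proved exponential mixing for bounded noise localized in space and time. Liu, Xiang and Zhang [LXZ] recently treated a localized Ornstein–Uhlenbeck force with Navier-slip conditions. They leave open both direct localized white forcing and the no-slip condition. Part (a) treats the two together. Unlike [LXZ], we force infinitely many modes.

*The particles.* Bedrossian, Blumenthal and Punshon-Smith proved Lagrangian chaos [BBP1] and exponential scalar mixing [BBP2] on $\mathbb T^2$, for noise nondegenerate in all high Fourier modes. Cooperman and Rowan [CR] needed only four forced modes. Nersesyan, Zhang and Zhou [NZZ] proved chaos for bounded noise on a few modes. Agresti, Cooperman and Flynn [ACF] extended scalar mixing to time-mollified noise.

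All these Lagrangian results concern domains without boundary and forces acting throughout the fluid. To my knowledge, (b) and (c) are the first such results for the stochastic Navier–Stokes equations with no-slip walls, for any noise, and (b)–(d) are the first for localized forcing. We claim no rate in (b) and no moments for $K$.

### Method

We start from the idea of Koike, Sueur and Vergara-Hermosilla [KSV], who follow Horsin [Ho]. A remote force moves finitely many particles independently if the adjoint states with point sources at the particles are linearly independent on the control region. This independence is a unique continuation statement.

Section 3 proves such a statement along random trajectories, with moving sources and dipoles. Only the adjoint vorticity is observed, and we compensate for this by using the roughness of the noise. We then perturb the force to move the particles, and erase the perturbation of the velocity faster than the flow can amplify it. What remains is a diffeomorphism of $D$, called a holonomy. Any obstruction to mixing or chaos is invariant under holonomies, and Section 3 supplies enough of them to exclude it.

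## 2. Estimates

Let $\Pi$ be the orthogonal projection onto $H$, $A$ the Stokes operator, and $B(u,v)=\Pi(u\cdot\nabla v)$. Put $Y=H\cap H^{3/8}$. By [FM] and Stokes regularity, $X=\operatorname{dom}A^{9/8}$, $Y=\operatorname{dom}A^{3/16}$, and $\Pi:H^{3/8}\to Y$ is bounded. Also $X\subset C^{1,1/4}(\bar D)$.

Since $\|e^{-\nu tA}\|_{Y\to X}\le Ct^{-15/16}$, on time intervals of length at most one we have
$$\sup\|f\|_X\le C\|f(0)\|_X+C\sup\|\dot f+\nu Af\|_Y.\tag{2}$$
The algebra property of $H^{3/2}$ and interpolation give
$$\|B(u,v)\|_Y\le C\|u\|_{H^{3/2}}\|v\|_{H^{3/2}},\qquad \|v\|_{H^{3/2}}\le C\min\{\|v\|_V^{3/5}\|v\|_X^{2/5},\ \|v\|_H^{1/3}\|v\|_X^{2/3}\}.\tag{3}$$

Let $E$ be the Banach space of continuous paths on $[0,1]$, starting at zero, with values in the $H^{10}$-closure of $\operatorname{span}\{g_j\}$. The noise increments $w_n\in E$ over $[n,n+1]$ are independent, with a common Gaussian law $\mathbf P$. Write $\mathbf w=(w_n)_{n\ge0}$, $u_n=u(n)$ and $u_{n+1}=S(u_n,w_n)$.

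Let $\mathcal H\subset E$ consist of the finite sums $\sum g_j\int_0^ta_j$ with $a_j$ continuous. These are Cameron–Martin directions. Set $d(x)=\min\{1,\operatorname{dist}(x,\partial D)\}$, with $d=1$ on the torus. With constants that may increase from line to line, put
$$\Theta^H=C(1+\|u_0\|_H)^Ce^{C\|w\|_E},\qquad \Theta=\Theta^H\log(e+\|u_0\|_X).$$

**Lemma 2.** *Let $(u_0,w)\in X\times E$.*

1. *The solution $u\in C([0,1];X)$ and the field $d^8\nabla^2u\in L^1(0,1;C_b(D))$ are $C^1$ functions of $(u_0,w)$. Their norms, and their Lipschitz constants on the unit ball about $(u_0,w)$, are at most $e^\Theta$. Moreover $\int_0^1\|\nabla u\|_\infty\le\Theta$.*
2. *For $t>0$, the map $(u_0,w)\mapsto u(t)$ is Lipschitz from bounded subsets of $H\times E$ to $X$. Also $\log(e+\|u_1\|_X)\le\Theta^H$.*
3. *With the same noise, $\|u'(t)-u(t)\|_H\le\exp(C\int_0^t\|u\|_V^2)\|u_0'-u_0\|_H$. If $\|w\|_E$ is small, then $\|u_1\|_H\le e^{-c}\|u_0\|_H+C\|w\|_E$.*
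4. *If $w$ is continuous in every $H^m$, then $u$ and $\partial_t(u-w)$ belong to $C((0,1];C^\infty_{\rm loc}(D))$.*

*Proof.* The function $\tilde u=u-w$ solves $\partial_t\tilde u+\nu A\tilde u=-\nu Aw-B(u,u)$. Local existence and smooth dependence in $X$ follow from (2), (3) and the implicit function theorem. The energy inequality
$$\tfrac d{dt}\|\tilde u\|_H^2+2\nu\|\tilde u\|_V^2\le C\|w\|_E(1+\|u\|_H)\|\tilde u\|_H$$
gives $\sup\|u\|_H^2+\int\|u\|_V^2\le\Theta^H$ and the second assertion of item 3.

For $y=e+\|w\|_E^2+\|\tilde u\|_V^2$, Ladyzhenskaya's inequality gives
$$\dot y+\nu\|A\tilde u\|_H^2\le C(1+\|u\|_H^2\|u\|_V^2)\,y.$$
Hence $\sup\log y+\int\|A\tilde u\|_H^2/y\le C\log y(0)+\Theta^H$. Since $\int y\le\Theta^H$, Cauchy–Schwarz yields
$$\int\|Au\|_H\le\Theta^H\log^{1/2}(e+\|u_0\|_X).$$
By (2), (3) and Young's inequality,
$$\sup\|u\|_X\le C(\|u_0\|_X+\|w\|_E+\sup\|u\|_V^6)\le e^\Theta.$$
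The Brezis–Gallouet inequality $\|\nabla u\|_\infty\le C(1+\|Au\|_H)\log^{1/2}(e+\|u\|_X)$ now bounds $\int\|\nabla u\|_\infty$ by $\Theta$.

For two solutions, $\rho=\tilde u'-\tilde u$ satisfies
$$\tfrac d{dt}\|\rho\|_H^2\le C\|u\|_V^2\|\rho\|_H^2+C(1+\|u'\|_H^2+\|u\|_V^2)\|w'-w\|_E^2.$$
This completes item 3. With $R=1+\sup(\|u\|_X+\|u'\|_X)$, (2) and (3) give
$$\sup\|\rho\|_X\le C\|\rho(0)\|_X+CR^3(\sup\|\rho\|_H+\|w'-w\|_E),$$
which is the Lipschitz bound for $u$.

For item 2, start the estimate of $y$ at a time $t_0\le t/4$ with $y(t_0)\le\Theta^H/t$. Then apply (2) and (3) as above to $(s-t_0)^3\tilde u(s)$, and next to $(s-t/2)^3\rho(s)$. Data in $H$ are reached by approximation.

For the second derivatives, let $\chi\asymp d^8$ be the eighth power of a smooth defining function of $D$, extended by zero. On the torus take $\chi=1$. The function $\chi\operatorname{curl}\tilde u$ solves a heat equation without boundary, with initial value in $H^{5/4}$. Its right-hand side lies in $C([0,1];H^{1/4})$ and is a continuous quadratic polynomial of $(u,w)\in C([0,1];X)\times E$. Duhamel's formula expresses $\chi\operatorname{curl}\tilde u$ as such a polynomial with values in $L^1(0,1;H^{17/8})$. By div–curl regularity the same holds for $\chi u$ with values in $L^1(0,1;H^{25/8})$. Since $H^{25/8}\subset C^2_b$, item 1 follows.

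Repeating this argument with interior cutoffs gains $7/8$ of a derivative each time, and proves item 4 for $u$. Finally, $\partial_t\tilde u\in C([0,1];H)$ is divergence free, and its curl is smooth in the interior by the vorticity equation. ∎

By Itô's formula, all moments of $\|u(t)\|_H$ are bounded in time. Stationary measures exist and have these moments [KS]. Item 2 and Fernique's theorem show that $\Theta_n=\Theta(u_n,w_n)$ has all moments bounded in $n$, both for fixed $u_0\in X$ and for stationary $u_0$. In particular,
$$\Theta_n=o(n)\quad\text{almost surely.}\tag{4}$$

## 3. Linear Lagrangian controllability

Let $x_*$ be the centre of $\omega$, and write $j^mf(x)$ for the $m$-jet of $f$ at $x$. By (N), the jets $j^3g_j(x_*)$ span the space of divergence-free 3-jets. Indeed, a functional annihilating them defines a distribution supported at $x_*$ that annihilates the $s_j$.

Thus $j^3w(t)(x_*)$ is a Brownian motion with positive definite covariance $Q$ on that space. Let $E_0$ be the set of paths that are continuous in every $H^m$ and for which this jet has dyadic quadratic covariation $|I|Q$ on each dyadic interval $I$. Then $\mathbf P(E_0)=1$.

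Given $(u_0,w)$ and $h\in\mathcal H$, let
$$\dot v_h+\nu Av_h+B(u,v_h)+B(v_h,u)=\dot h,\quad v_h(0)=0,\qquad \xi_h=\int_0^1(\varphi^t)^*v_h(t)\,dt,$$
where $\varphi^*f=(\nabla\varphi)^{-1}f\circ\varphi$. The field $\xi_h$ is $C^1$ and divergence free in $D$. The variation of $\varphi^1$ in the direction $h$ is $(\nabla\varphi^1)\xi_h$. Let $\mathcal J=\mathbb R^2\times\mathfrak{sl}_2$ be the space of divergence-free 1-jets.

**Proposition 3.** *Let $u_0\in X$, $w\in E_0$, $k\ge0$, and let $x_1,\dots,x_k\in D$ be distinct. Then*
$$\mathcal H\ni h\mapsto\big(v_h(1),\,j^1\xi_h(x_1),\dots,j^1\xi_h(x_k)\big)$$
*has dense range in $X\times\mathcal J^k$.*

*Proof.* Suppose $(q,l_1,\dots,l_k)$ annihilates the range. Define
$$\mathcal L(v)=\langle q,v(1)\rangle+\int_0^1\sum_il_i\big(j^1[(\varphi^t)^*v(t)](x_i)\big)\,dt.$$

*Step 1: the adjoint state.* Let $v^{s,y}$ solve the homogeneous linearized equation from $y\in Y$ at time $s$, and be zero before $s$. The singular Gronwall lemma gives $\|v^{s,y}(t)\|_X\le C(t-s)^{-15/16}\|y\|_Y$. Therefore
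$$\langle\psi(s),f\rangle=\mathcal L(v^{s,\Pi f})$$
defines $\psi(s)\in H^{-3/8}(D)$, with norm at most $C(1-s)^{-15/16}$. It is divergence free and annihilates constant fields, since $\Pi$ kills gradients and constants.

By Duhamel's formula,
$$\mathcal L(v)=\int_0^1\langle\psi,\ \dot v+\nu Av+B(u,v)+B(v,u)\rangle\,dt\tag{5}$$
whenever $v(0)=0$ and the force on the right lies in $C([0,1];Y)$.

Put $\zeta=\operatorname{curl}\psi$. Taking $v=v_h$ and using (N) gives $\zeta=0$ on $(0,1)\times\omega$. Let $O$ be $(0,1)\times D$ with the curves $(t,\varphi^t(x_i))$ removed. Taking $v=\nabla^\perp f$ with $f\in C_c^\infty(O)$ gives
$$\partial_t\zeta+\nu\Delta\zeta=-\operatorname{curl}\big[(\nabla\psi+\nabla\psi^T)u\big],\qquad \Delta\psi=\nabla^\perp\zeta\quad\text{in }O.\tag{6}$$

Multiplication by $u$ is bounded on $H^r_{\rm loc}$ for $|r|\le9/4$. If $\psi\in L^2_tH^s_x$ locally, with $-3/8\le s\le3$, then parabolic regularity gives $\zeta\in L_t^2H_x^s$, and elliptic regularity gives $\psi\in L_t^2H_x^{s+1}$. Iterating, we obtain $\psi\in L_t^2H_x^3$ and $\partial_t\zeta\in L^2$ locally in $O$. Expanding the curl in (6) gives
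$$|\partial_t\zeta+\nu\Delta\zeta|+|\Delta\psi|\le C(|\nabla\zeta|+|\nabla\psi|).\tag{7}$$

*Step 2: an algebraic constraint in $\omega$.* For a.e. $t$, the field $\psi(t)$ is curl free and divergence free in $\omega$. So $F=\partial_1\psi_1-i\partial_2\psi_1$ is holomorphic there. Introduce the complex strain
$$\sigma=(\partial_1u_1-\partial_2u_2)-i(\partial_1u_2+\partial_2u_1),$$
where in this step subscripts denote components. In $\omega$, direct computation gives
$$\operatorname{curl}[(\nabla\psi+\nabla\psi^T)u]=2\operatorname{Im}(\bar F\sigma).$$
This vanishes by (6), because $\zeta=0$. Wherever $F\sigma\ne0$, it follows that $\arg\sigma=\arg F$ modulo $\pi$, so $\arg\sigma$ is harmonic.

Now $|\sigma|^4\Delta\arg\sigma$ equals
$$\mathcal N(j^3u)=\operatorname{Im}\Big[\bar\sigma^2\big(\sigma\Delta\sigma-(\partial_1\sigma)^2-(\partial_2\sigma)^2\big)\Big].$$
If $F(t,\cdot)\not\equiv0$, its zeros are isolated, and so $\mathcal N(j^3u(t))=0$ throughout $\omega$. The polynomial $\mathcal N$ is not identically zero on divergence-free jets: for the field $(x+y^3/3,-y)$ it equals $-16$ at the origin.

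*Step 3: the noise violates the constraint.* We use quadratic variation, in the spirit of [MP]. By Lemma 2(4), $J_t=j^3u(t)(x_*)$ differs from $j^3w(t)(x_*)$ by a $C^1$ function for $t>0$.

If a polynomial $p$ vanishes along $J_t$ on a dyadic interval, then the quadratic variation $\int\langle Q\nabla p,\nabla p\rangle(J_t)\,dt$ of $p(J_t)$ is zero. Hence all first derivatives of $p$ vanish along $J_t$. By induction all derivatives do, and $p=0$.

Consequently $\mathcal T=\{t\in(0,1):\mathcal N(J_t)\ne0\}$ is open and dense. By Step 2, for a.e. $t\in\mathcal T$ the field $\psi(t)$ equals a constant $c(t)$ on $\omega$.

*Step 4: unique continuation* (compare [FL]). We use the classical local Carleman estimates [SS, LL]. Suppose $\rho(t,x)$ is smooth with $\nabla_x\rho\ne0$ at a point, and let $\Phi=e^{a\rho}$ with $a$ large. Then, for $P=\Delta$ or $P=\partial_t+\nu\Delta$, all large $\tau$, and $f$ supported near that point,
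$$\tau^3\|e^{\tau\Phi}f\|_{L^2_{t,x}}^2+\tau\|e^{\tau\Phi}\nabla_xf\|_{L^2_{t,x}}^2\le C\|e^{\tau\Phi}Pf\|_{L^2_{t,x}}^2.$$

Apply these to cutoffs of $\psi-c(t)$ and $\zeta$, and add. The right side of (7) is absorbed for large $\tau$. After the usual convexification of $\rho$, this gives unique continuation of the pair $(\psi-c,\zeta)$ across every smooth hypersurface whose normal has a nonzero spatial component.

Widening space-time ellipsoids in the spatial directions then propagates the zero set from $\mathcal T\times\omega$ along the time slices of $O$. These slices are connected. Thus, for a.e. $t\in\mathcal T$, the distribution $\psi(t)-c(t)$ is supported at finitely many points. It lies in $H^{-3/8}$, so it is zero. Since $\psi(t)$ annihilates constants, $\psi(t)=0$.

*Step 5: the sources vanish.* In (5) take $v=a(t)f(x)$, with $a\in C_c^\infty(\mathcal T)$ and $f\in C_c^\infty(D)$ divergence free. This gives
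$$\sum_il_i\big(j^1[(\varphi^t)^*f](x_i)\big)=0\qquad(t\in\mathcal T).$$
The jets of $f$ at the distinct points $\varphi^t(x_i)$ are arbitrary, and pullback is an isomorphism of $\mathcal J$. Hence all $l_i=0$. Finally, for $y\in X$ we have $\langle q,v^{s,y}(1)\rangle=0$ along a sequence $s\to1$. Thus $q=0$. ∎

## 4. Coupling and proof of (a)

Let $Z$ be $X$, or its product with a flat torus, and write $|z'-z|$ for the distance. Call a $C^1$ map $F:Z\times E\to Z$ *admissible* if, on $Z\times E_0$, the operator $\partial_zF$ is compact and $\partial_wF(\mathcal H)$ is dense. By Lemma 2(2) and Proposition 3, $S$ is admissible.

Compensating a compact derivative by one with dense range is an idea of [KNS], used for white noise in [LLL]. Our version needs only translations of the noise.

**Lemma 4.** *Let $F$ be admissible, $K\subset Z$ compact, and $\varepsilon>0$. There are $\delta,C>0$, a variable $w\sim\mathbf P$, and an event $\mathsf B$ of probability less than $\varepsilon$, with the following property. For $z\in K$ and $|z'-z|\le\delta$, there are random $\hat w,w'$ such that:*

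- *$w'\sim\mathbf P$, $\ \mathbb P(w'\ne\hat w)\le C|z'-z|$, and $\|\hat w-w\|_E\le C|z'-z|$;*
- *on $\mathsf B$, $\hat w=w$;*
- *off $\mathsf B$, $|F(z',\hat w)-F(z,w)|\le\varepsilon|z'-z|$.*

*Proof.* Choose a compact $K'\subset E_0$ with $\mathbf P(K')>1-\varepsilon$. At each point of $K\times K'$, approximate $\partial_zF$ by a finite-rank operator and use density. This gives a finite-rank $R$ with values in $\mathcal H$ such that
$$\|\partial_zF+\partial_wF\,R\|<\varepsilon.$$
The inequality is an open condition. By compactness there is $r>0$ such that, for each $(z,w)\in K\times K'$, a single $R$ works on the product of the $3r$-balls about $z$ and $w$.

Choose finite $r$-nets $\{z^j\}\subset K$ and $\{w^i\}_{i\ge1}\subset K'$, with corresponding operators $R_{ij}$. Take a Lipschitz partition of unity $(p_i)_{i\ge0}$ on $E$, with $p_0=0$ on $K'$ and $p_i$ supported within distance $2r$ of $w^i$ for $i\geq1$.

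Given $w$, draw a label $\iota=i$ with probability $p_i(w)$, and let $\mathsf B=\{\iota=0\}$. Let $z^j$ be the first net point within distance $r$ of $z$. Put $h_0=0$, $h_i=R_{ij}(z'-z)$ and $\hat w=w+h_\iota$. For small $\delta$, the mean value inequality gives the contraction.

For measurable $|f|\le1$, the Lipschitz property of $p_i$ and then the Cameron–Martin theorem give
$$\mathbb Ef(\hat w)=\sum_i\int(fp_i)(w+h_i)\,d\mathbf P+O(|z'-z|)=\int f\,d\mathbf P+O(|z'-z|),$$
uniformly in $f$. Take $w'$ maximally coupled to $\hat w$. ∎

These couplings, and those built from them below, depend measurably on $(z,z')$.

**Proof of Theorem 1(a).** Put $J=\exp(C\int_0^2\|u\|_V^2)$, with $C$ from Lemma 2(3), and $W(u)=e^{\eta\|u\|_H^2}$. Apply Itô's formula to $e^{ct}\|u\|_H^2$ and use the exponential supermartingale bound. For suitably small $\eta,\alpha\in(0,1)$ and some $q<1$, this gives
$$\mathbb E\big(J^\alpha W(u_2)\big)^2\le CW(u_0)^{2q}.\tag{8}$$

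Let $\varrho(u,u')=\|u-u'\|_H^\alpha W(u)$. We claim that for some $C_1\ge1$ and all $u_0,u_0'\in H$, the two solutions can be coupled on $[0,2]$ with a failure event $\mathsf F$ such that
$$\mathbb P(\mathsf F)\le C_1\varrho(u_0,u_0'),\qquad \mathbb E[\varrho(u_2,u_2');\mathsf F^c]\le\tfrac12\varrho(u_0,u_0').\tag{9}$$

If $\|u_0\|_H\ge R$ with $R$ large, use the same noise and $\mathsf F=\emptyset$. Then (8) gives (9).

Suppose $\|u_0\|_H<R$ and $\|u_0'-u_0\|_H\le\delta'$, with $\delta'$ small. Use the same noise $w_0$ in the first step, and fix a compact set of noises of probability greater than $1-\varepsilon$. When $w_0$ lies in this set, Lemma 2(2), applied on two half intervals, puts $u_1$ in a fixed compact subset of $X$. It also gives $\|u_1'-u_1\|_X\le C_2\|u_0'-u_0\|_H$, with $C_2\ge1$.

In that case apply Lemma 4 with $\varepsilon/C_2$ in the second step, with failure meaning $w'\ne\hat w$. Otherwise use the same noise again. By (8) and Cauchy–Schwarz, the expectation in (9) is at most $C(\varepsilon^\alpha+\sqrt\varepsilon)\varrho(u_0,u_0')$. Choosing $\varepsilon$, then $\delta'$, then $C_1$ gives (9).

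In the remaining case $\|u_0'-u_0\|_H>\delta'$, declare failure and enlarge $C_1$. This proves the claim.

Iterate (9) until the first failure. The total failure probability is at most $2C_1\varrho(u_0,u_0')$. Set
$$d_*(u,u')=\min\{1,\ 8C_1\varrho(u,u'),\ 8C_1\varrho(u',u)\}.$$
Whenever $d_*(u_0,u_0')<1$, we obtain $\mathbb Ed_*(u_{2n},u'_{2n})\le\frac34d_*(u_0,u_0')$ for all $n\ge1$.

By Lemma 2(3), a long run of small noise brings any bounded set close to zero. So for each ball of $H$ and each large $n$, the same-noise coupling keeps $\mathbb Ed_*(u_{2n},u_{2n}')$ uniformly below $1$ on that ball. Also $\mathbb E\|u(t)\|_H^2\le e^{-ct}\|u_0\|_H^2+C$.

These are the contraction, smallness and Lyapunov hypotheses of the weak Harris theorem [HMS, Theorem 4.8]. That theorem gives uniqueness of $\mu$. It also says that, at some fixed time, the semigroup halves the transport cost associated with
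$$[d_*(u,u')(1+\|u\|_H^2+\|u'\|_H^2)]^{1/2}.$$
This cost dominates $\min\{1,\|u-u'\|_H\}$, so (a) follows. ∎

By Lemma 2(2), the law of $u_n$ also converges weakly to $\mu$ in $X$. We next show that couplings can be made arbitrarily fast.

**Lemma 5.** *Let $F$ be admissible and let $m$ be stationary for $z_{n+1}=F(z_n,w_n)$. Suppose $|F(z',w)-F(z,w)|\le L(z,w)|z'-z|$ for $|z'-z|\le1$, where $L\ge1$ and $\log L\in L^1(m\otimes\mathbf P)$.*

*For any $\kappa,\varepsilon>0$ there are $\delta,C>0$ and a set $Z_\varepsilon$ with $m(Z_\varepsilon)>1-\varepsilon$ such that the following holds. If $z\in Z_\varepsilon$ and $|z'-z|\le\delta$, the noises can be coupled so that, with probability at least $1-\varepsilon$,*
$$|z_n'-z_n|+\|w_n'-w_n\|_E\le Ce^{-\kappa n}|z'-z|\quad\text{for all }n.$$

*Proof.* Use independent copies $(w_n,\mathsf B_n)$ from Lemma 4, with contraction factor at most $e^{-\kappa-1}$. When $z_0\sim m$, the sequence
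$$b_n=(\kappa+1+\log L(z_n,w_n))\,\mathbf 1_{\{z_n\notin K\}\cup\mathsf B_n}$$
is stationary. Take $K$ so large and $\mathbb P(\mathsf B)$ so small that $\mathbb Eb_0<\varepsilon^2/2$.

By the maximal ergodic inequality, the event $\mathsf G=\{\sum_{j<n}b_j\le n\ \forall n\}$ fails with probability less than $\varepsilon^2/2$. Let $Z_\varepsilon=\{z:\mathbb P_z(\mathsf G)\ge1-\varepsilon/2\}$. Markov's inequality gives $m(Z_\varepsilon)>1-\varepsilon$.

Define $\hat z_0=z'$ and $\hat z_{n+1}=F(\hat z_n,\hat w_n)$. If $z_n\in K$ and $|\hat z_n-z_n|\le e^{-\kappa n}|z'-z|$, obtain $\hat w_n,w_n'$ from Lemma 4. Otherwise put $\hat w_n=w_n'=w_n$. On $\mathsf G$, induction gives
$$|\hat z_n-z_n|\le e^{-(\kappa+1)n+\sum_{j<n}b_j}|z'-z|\le e^{-\kappa n}|z'-z|.$$
Given the past, $w_n'$ has law $\mathbf P$, so the $w_n'$ are independent. Finally, $\mathbb P(\exists n:w_n'\ne\hat w_n)\le C\delta\sum_n e^{-\kappa n}\le\varepsilon/2$ for small $\delta$. ∎

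## 5. Holonomies

In Sections 5–8, $u_0\sim\mu$ unless it is specified. Let $\Lambda_t=\exp\int_0^t\|\nabla u\|_\infty$. Since $u$ vanishes on the boundary, Gronwall's lemma gives
$$|\nabla\varphi^t|\le\Lambda_t,\qquad \Lambda_t^{-1}\le\frac{d\circ\varphi^t}{d}\le\Lambda_t,\qquad d^8|\nabla^2\varphi^t|\le C\Lambda_t^{11}\int_0^t\|d^8\nabla^2u\|_\infty.$$
By Lemma 2, (4) and the ergodic theorem, there are a deterministic $\kappa_0>0$ and an almost surely finite $M$ with
$$\Lambda_t+\|d^8\nabla^2\varphi^t\|_\infty\le Me^{\kappa_0t}.\tag{10}$$

For vector fields put $[f]=\sup_D(|f|/d+d^8|\nabla f|)$. Then
$$[f]\le C\|f\|_X,\qquad [(\varphi^t)^*f]\le CM^{10}e^{10\kappa_0t}[f].\tag{11}$$

For two solutions $u,u'$, the map $\Psi_t=(\varphi^t)^{-1}\circ\varphi'^t$ is the flow of
$$\Xi_t=(\varphi^t)^*(u'(t)-u(t)).$$
Call the pair *asymptotic* if $\|u'_n-u_n\|_X\to0$ and $[\Xi_t]=O(e^{-(\kappa_0+1)t})$.

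For an asymptotic pair, $d\circ\Psi_t/d$ is bounded above and below. Thus trajectories stay in compact subsets of $D$, on which $\Xi$ is integrable in time in the $C^1$ norm. Hence $\Psi_t^{\pm1}\to\Psi^{\pm1}$ in $C^1_{\rm loc}(D)$, for an area-preserving diffeomorphism $\Psi$ of $D$. We call $\Psi$ the *holonomy* of the pair, as in partially hyperbolic dynamics [AV].

**Lemma 6.** *For $\varepsilon>0$ there are $\delta,C>0$ and $X_\varepsilon\subset X$ with $\mu(X_\varepsilon)>1-\varepsilon$ such that the following holds. Solutions from $u_0\in X_\varepsilon$ and $u_0'$ with $\|u_0'-u_0\|_X\le\delta$ can be coupled so that, with probability at least $1-\varepsilon$, they are asymptotic and*
$$\int_0^\infty[\Xi_t]\,dt\le C\|u_0'-u_0\|_X.$$

*Proof.* Apply Lemma 5 to $S$ with $\kappa=11\kappa_0+2$. On the coupling event, Lemma 2(1) gives
$$\sup_{[n,n+1]}\|u'-u\|_X\le Ce^{\Theta_n-\kappa n}\|u_0'-u_0\|_X.$$
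The variables $M$ and $\sup_ne^{\Theta_n-n}$ are finite and depend only on $(u_0,\mathbf w)$. Outside a set of $u_0$ of small measure, they are bounded by a constant with conditional probability close to one. Now use (11). ∎

Let $\mathcal G$ be any measurable set of pairs $(u_0,\mathbf w)$ of full $\mu\otimes\mathbf P^{\mathbb N}$ measure. Let $\operatorname{Hol}(u_0)$ be the set of holonomies of asymptotic pairs $(u_0,\mathbf w),(u_0,\mathbf w')\in\mathcal G$. Let $\mathcal V(u_0)$ be the set of weak-$*$ limits in $W^{1,\infty}_{\rm loc}$ of sequences
$$\tau_j^{-1}(\Psi^{(j)}-\mathrm{id}),\qquad \tau_j\downarrow0,\quad\Psi^{(j)}\in\operatorname{Hol}(u_0).$$
These fields are locally Lipschitz. They are divergence free because $\det\nabla\Psi^{(j)}=1$.

**Proposition 7.** *For $\mu$-a.e. $u_0$ the following holds. Given distinct $x_1,\dots,x_k\in D$, jets $J_i\in\mathcal J$ and $\varepsilon>0$, some $\xi\in\mathcal V(u_0)$ satisfies $|j^1\xi-J_i|<\varepsilon$ a.e. near $x_i$, for every $i$.*

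*Proof.* Fix a countable set $\mathcal H_0\ni0$ dense in $\mathcal H$ for the norm of $E$. By Fubini, stationarity and the Cameron–Martin theorem, for a.e. $u_0$ we can fix $w_0\in E_0$ such that:

- $u_1=S(u_0,w_0)$ belongs to $X_{1/j}$ for some $j\ge2$;
- for all rational $\tau$ and all $h\in\mathcal H_0$, almost every continuation of $(u_0,w_0+\tau h)$ lies in $\mathcal G$.

Fix $h\in\mathcal H_0$, and put $w_0'=w_0+\tau h$ with $\tau>0$ small and rational. Then $u'-u=\tau v_h+o(\tau)$ in $C([0,1];X)$. Apply Lemma 6 from time $1$. Its event has positive probability, so it contains a realization for which both trajectories lie in $\mathcal G$. This pair is asymptotic, and
$$\int_0^1[\Xi_t-\tau(\varphi^t)^*v_h]\,dt=o(\tau),\qquad \int_1^\infty[\Xi_t]\,dt\le C_*\tau\|v_h(1)\|_X+o(\tau).$$
The constant $C_*$ depends on $(u_0,w_0)$ but **not on $h$**.

It follows that $\Psi_t=\mathrm{id}+O(\tau)$ in $C^1_{\rm loc}$, uniformly in $t$. Insert this into $\Psi-\mathrm{id}=\int_0^\infty\Xi_t\circ\Psi_t\,dt$ and into its spatial derivative. For each compact $K\subset D$ we get
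$$\limsup_{\tau\to0}\|\tau^{-1}(\Psi-\mathrm{id})-\xi_h\|_{C^1(K)}\le C_KC_*\|v_h(1)\|_X,$$
with $C_K$ independent of $h$.

Take $K$ to be a neighbourhood of the $x_i$. By Proposition 3, choose $h$ so that the right side and all $|j^1\xi_h(x_i)-J_i|$ are less than $\varepsilon/3$. Any subsequential limit as $\tau\to0$ is the required field. ∎

**Lemma 8.** *Let $\xi_1,\dots,\xi_N$ be locally Lipschitz, divergence-free fields forming a basis at each point of an open subset of $\mathbb R^N$. If $\Gamma\in L^\infty$ and $b_i=\operatorname{div}(\Gamma\xi_i)\in L^\infty_{\rm loc}$, then $\Gamma$ is locally Lipschitz. If all $b_i=0$, it is locally constant.*

*Proof.* Write the coordinate fields as $e_j=\sum_ia_{ji}\xi_i$, with locally Lipschitz coefficients. Then $\sum_i\xi_i\cdot\nabla a_{ji}=\operatorname{div}e_j=0$. The product rule, justified by mollifying $a_{ji}$, gives $\partial_j\Gamma=\sum_ia_{ji}b_i$. ∎

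## 6. Mixing of particles

Let $P$ be the Markov operator of the $k$-particle chain. Since the flow preserves area, $\mu\otimes\mathrm{Leb}^k$ is stationary. We must show that $P^nG\rightharpoonup\int G$ in $L^2$. It suffices to treat $G(u,x)=a(u)g(x)$, with $a$ bounded Lipschitz on $H$ and $g\in L^\infty(D^k)$. Maps of $D$ act diagonally on $D^k$.

Let $\Gamma$ be a weak limit point of $G_n=a(u_n)\,g\circ\varphi^n$ in $L^2(\mu\otimes\mathbf P^{\mathbb N}\otimes\mathrm{Leb}^k)$. Put $\mathcal F_m=\sigma(u_0,x,w_0,\dots,w_{m-1})$. Since $\|P^nG\|_2$ is nonincreasing,
$$\|\mathbb E(G_n|\mathcal F_m)-\mathbb E(G_n|\mathcal F_0)\|_2^2=\|P^{n-m}G\|_2^2-\|P^nG\|_2^2\to0.$$
Hence $\mathbb E(\Gamma|\mathcal F_m)=\mathbb E(\Gamma|\mathcal F_0)$ for all $m$, so $\Gamma=\Gamma(u_0,x)$.

By Mazur's lemma, some convex combinations of the $G_n$, with indices tending to infinity, converge strongly to $\Gamma$. After passing to a subsequence, they converge in $L^2(D^k)$ for every $(u_0,\mathbf w)$ in a set $\mathcal G$ of full measure.

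Take an asymptotic pair in $\mathcal G$ with the same $u_0$, and let $f\in C_c^\infty(D^k)$. Since $\varphi'^n=\varphi^n\circ\Psi_n$,
$$\int G_n'\,(f\circ\Psi_n)=a(u_n')\int(g\circ\varphi^n)f=\int G_nf+o(1).$$
Taking the convex combinations gives $\int\Gamma(u_0,\cdot)(f\circ\Psi-f)=0$ for all $\Psi\in\operatorname{Hol}(u_0)$. Dividing by $\tau_j$ and passing to the limit, we obtain
$$\operatorname{div}\big(\Gamma(u_0,x)\,(\xi(x_1),\dots,\xi(x_k))\big)=0\qquad\text{for all }\xi\in\mathcal V(u_0).$$

By Proposition 7, these fields contain a basis near every tuple of distinct points. Such tuples form a connected set of full measure. By Lemma 8, $\Gamma$ does not depend on $x$. Integrating in $x$ and using (a) gives $\Gamma=\mu(a)\int g$. Thus the chain is mixing.

For $g\in C(\bar D)$, the case $k=2$ gives
$$\mathbb E\Big(\int\theta_ng\Big)^2=\int(\theta_0\otimes\theta_0)\,P^n(g\otimes g)\,d\mu\,d\mathrm{Leb}^2\to0.$$
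Since $\|\theta_n\|_2$ is constant and $L^2\subset(H^1)^*$ is compact, $\|\theta_n\|_{-1}\to0$ in probability. For $t\in[n,n+1]$ we have $\|\theta_t\|_{-1}\le e^{\Theta_n}\|\theta_n\|_{-1}$, and the law of $\Theta_n$ does not depend on $n$. Bounded convergence now proves (b) for the stationary solution.

## 7. Positivity of the Lyapunov exponent

By Section 6 and the subadditive ergodic theorem, $n^{-1}\log|\nabla\varphi^n(x)|$ converges a.e. to a constant $\lambda\ge0$. By (4), so does the limit in continuous time. Suppose that $\lambda=0$. We use the following theorem.

**Invariance principle** (Ledrappier [L]; see also [AV]). *Let $T$ be an invertible measure-preserving map of a standard probability space. Let $\mathsf A$ be a log-integrable $SL_2(\mathbb R)$ cocycle with zero exponents. Suppose $\mathsf A$ is measurable for a $\sigma$-algebra $\mathcal B$ such that $T^{-1}\mathcal B\subset\mathcal B$ and the $T^n\mathcal B$ generate. Then every measurable family $\pi$ of probability measures on the projective line $\mathbb P^1$ with $\pi\circ T=\mathsf A_*\pi$ is $\mathcal B$-measurable.*

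Following the backward viewpoint of [CR], put
$$\pi_n(u_0,\mathbf w,x)=\big(\nabla\varphi^n(x)^{-1}\big)_*\mathrm{unif}.$$
Probability measures on $\mathbb P^1$ form a compact convex subset of $H^{-1}(\mathbb P^1)$. Apply weak compactness and Mazur's lemma to the Cesàro means of $\pi_n$. We obtain convex combinations $\sum_nc_{jn}\pi_n$ converging a.e. to a family $\pi$, with
$$\max_nc_{jn}+\sum_n|c_{j,n+1}-c_{jn}|\to0.$$

Let $T$ be the shift of the two-sided stationary process $(u_n,x_n,w_n)$, where $x_n$ is the particle position, and let $\mathsf A=\nabla\varphi^1(x_0)$. From $\mathsf A_*\pi_{n+1}=\pi_n\circ T$ we get $\mathsf A_*\pi=\pi\circ T$.

Apply the invariance principle to $T^{-1}$ and the inverse cocycle, with $\mathcal B=\sigma(u_n,x_n,w_{n-1}:n\le0)$. It shows that $\pi$ is $\mathcal B$-measurable. But $\pi$ is a function of $(u_0,x_0,\mathbf w)$, and $\mathbf w$ is independent of $\mathcal B$. Therefore $\pi=\pi_{u_0,x}$ does not depend on $\mathbf w$.

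Let $\mathcal G$ be the full-measure set of $(u_0,\mathbf w)$ for which $\sum_nc_{jn}\pi_n\to\pi_{u_0,x}$ for a.e. $x$. Write $\hat\Psi(x,e)=(\Psi(x),\nabla\Psi(x)e)$ for the lift of a diffeomorphism to $D\times\mathbb P^1$. For an asymptotic pair in $\mathcal G$ with the same $u_0$, the chain rule gives
$$(\hat\Psi_n)_*(dx\,\pi_n')=dx\,\pi_n.$$
Since $\Psi_n^{\pm1}\to\Psi^{\pm1}$ in $C^1_{\rm loc}$, the measure $dx\,\pi_{u_0,x}$ is invariant under $\hat\Psi$ for every $\Psi\in\operatorname{Hol}(u_0)$.

Fix a typical $u_0$ and drop it from the notation. For a matrix $\mathsf b$ and $g\in C^\infty(\mathbb P^1)$, let $\mathsf b^\sharp g$ be the derivative of $g$ along the projective flow of $e^{s\mathsf b}$. It is linear in $\mathsf b$. Test the invariance against $f(x)g(e)$, divide by $\tau_j$, and pass to the weak-$*$ limit. This gives
$$\operatorname{div}\big(\pi_x(g)\,\xi\big)=\pi_x\big((\nabla\xi(x))^\sharp g\big)\qquad\text{for all }\xi\in\mathcal V(u_0).\tag{12}$$

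By Proposition 7, choose five such fields whose 1-jets are close to a fixed basis of $\mathcal J$ a.e. on a small disc. Arrange that the values of two of them form a basis of $\mathbb R^2$ there. Lemma 8 shows that $x\mapsto\pi_x(g)$ is locally Lipschitz on this disc.

So (12) holds pointwise a.e., as a linear relation satisfied by five independent jets. Therefore, for a.e. $x$ in the disc,
$$a\cdot\nabla_x\pi_x(g)=\pi_x(\mathsf b^\sharp g)\qquad\text{for all }(a,\mathsf b)\in\mathcal J.$$
Take $a=0$ and let $g$ run through a countable $C^1$-dense set. Then some $\pi_x$ is invariant under all of $SL_2(\mathbb R)$. This is impossible: rotation invariance forces the uniform measure, which diagonal matrices do not preserve. Hence $\lambda>0$.

## 8. Exponential mixing on the torus

Let $D=\mathbb T^2$. By Lemma 2(4), the stationary solution is smooth in space. Write $\mathbb E_u$ for expectation given $u_0=u$, and put
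$$\gamma_N(u)=\min_{x,\,|e|=1}\mathbb E_u\log|\nabla\varphi^N(x)e|.$$

**Lemma 9.** *$\int\gamma_N\,d\mu>0$ for some $N$.*

*Proof.* Consider the chain $z_n=(u_n,\varphi^n(x),\nabla\varphi^n(x)e)$ on $X\times\mathbb T^2\times\mathbb P^1$. By Lemma 2 and Gronwall's lemma, its transition map is $C^1$, with local Lipschitz constant $e^\Theta$. The same bound holds for the increment $\log|\nabla\varphi^1(x)e|$. By Lemma 2(2) and Proposition 3 with $k=1$, the map is admissible.

Suppose the lemma is false. Start the chain from $u_0\sim\mu$ and a measurable minimizer $(x,e)$ for $\gamma_N(u_0)$, and average the laws of $z_0,\dots,z_{N-1}$. These averages have first marginal $\mu$, so they are tight. Any limit point $m$ is stationary.

The function $r(z)=\mathbb E_u\log|\nabla\varphi^1(x)e|$ is continuous and dominated by a $\mu$-integrable function of $u$. Its integral against the $N$-th average is $N^{-1}\int\gamma_N\,d\mu$. Hence $\int r\,dm\le0$. By Birkhoff's theorem, the growth rate $\lim n^{-1}\log|\nabla\varphi^n(x)e|$ exists $m\otimes\mathbf P^{\mathbb N}$-a.e. and has mean $\int r\,dm$.

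On the other hand, by Oseledets' theorem and Fubini, for $\mu$-a.e. $u$ and Lebesgue-a.e. $(x',e')$ this rate is almost surely $\lambda$. For $m$-a.e. $z=(u,x,e)\in Z_\varepsilon$, choose such a point $z'=(u,x',e')$ within distance $\delta$, and apply Lemma 5 with $\kappa=1$.

On the coupling event, the $n$-th increments differ by at most $Ce^{\Theta_n-n}\to0$. So the rate from $z$ equals $\lambda$ with probability at least $1-\varepsilon$. Letting $\varepsilon\to0$ gives $\int r\,dm=\lambda>0$, a contradiction. ∎

Pseudodifferential arguments relating expansion on average to negative Sobolev norms appear in [BFP, DD]. We use a logarithmic version, which needs only second moments.

Work on mean-zero $L^2$, and let $\mathsf D=(-\Delta)^{1/2}$. For a smooth area-preserving $\varphi$, put $Uf=f\circ\varphi^{-1}$, and let $\ell\ge1$ satisfy $\|\nabla\varphi\|_\infty\le e^\ell$. The operator $U$ is unitary and has norm at most $e^\ell$ on $H^{\pm1}$.

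By the three lines theorem, $\mathsf D^{-s}U\mathsf D^s$ is holomorphic for $|\operatorname{Re}s|<1$, with norm at most $e^{\ell|\operatorname{Re}s|}$. Cauchy's estimates on $|s|<1/\ell$ show that
$$L=U^*(\log\mathsf D)U-\log\mathsf D$$
is bounded and self-adjoint, with $\|L\|\le e\ell$. They also give $\mathsf D^{-s}U\mathsf D^s=U(I-sL)+O(s^2\ell^2)$ for $|s|\le1/(2\ell)$.

Consequently, for every nonzero Hilbert–Schmidt operator $R$ and $0<s<1$,
$$\log\frac{\|\mathsf D^{-s}U\mathsf D^sR\|_{HS}^2}{\|R\|_{HS}^2}\le-2s\frac{\langle LR,R\rangle_{HS}}{\|R\|_{HS}^2}+Cs^2\ell^2.\tag{13}$$
The left side has absolute value at most $2s\ell$, which covers the case $s>1/(2\ell)$.

Let $U_n,L_n$ be the operators associated with $\varphi^n$, and put $\kappa_n(u)=\inf\operatorname{spec}\mathbb E_uL_n$ for $n\geq1$.

**Lemma 10.** *$\int\kappa_T\,d\mu>0$ for some integer $T\geq1$.*

*Proof.* We use two standard facts. First, by the change of variables theorem for pseudodifferential operators [Hö, §18.1], $L_N$ is, up to a compact operator, of order zero with principal symbol
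$$\log\big(|\nabla\varphi^N(x)^{-T}k|/|k|\big).$$
Second, classical operators of order zero and compact operators generate a separable $C^*$-algebra. The principal symbol identifies its quotient by the compact operators with $C(\mathbb T^2\times S^1)$ [Se].

The symbol map therefore commutes with Bochner expectations, and the essential spectrum of an operator is the range of its symbol. Since $|\mathsf A^{-T}k|=|\mathsf Ak^\perp|$ for $\mathsf A\in SL_2$, the essential spectrum of $\mathbb E_uL_N$ lies in $[\gamma_N(u),\infty)$.

Take $N$ from Lemma 9. Let $\Pi_M$ project onto the frequencies $0<|k|\le M$, and set
$$\alpha_M(u)=\inf\operatorname{spec}(\mathbb E_uL_N+M\Pi_M).$$
This increases with $M$, and $|\alpha_M(u)|\le\|\mathbb E_uL_N\|$. Unit approximate minimizers $f_M$ satisfy $\|\Pi_Mf_M\|^2=O(1/M)$, so they tend weakly to zero. Hence $\lim_M\alpha_M\ge\gamma_N$. Fix $M$ with $\int\alpha_M\,d\mu>0$.

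Telescoping gives $L_{nN}=\sum_{j<n}U_{jN}^*L_N^{(j)}U_{jN}$, where $L_N^{(j)}$ belongs to the flow over $[jN,(j+1)N]$. By the Markov property,
$$\frac1n\int\kappa_{nN}\,d\mu\ge\int\alpha_M\,d\mu-M\int\Big\|\frac1n\sum_{j<n}\mathbb E_u\big[U_{jN}^*\Pi_MU_{jN}\big]\Big\|\,d\mu(u).$$

Let $G(x,y)$ be the kernel of $\Pi_M$; it has mean zero. The operator inside the norm has kernel $n^{-1}\sum_{j<n}P^{jN}G(u,x,y)$, where $P$ is the two-particle Markov operator. By Section 6 and the mean ergodic theorem, this kernel tends to zero in $L^2(\mu\otimes\mathrm{Leb}^2)$. The Hilbert–Schmidt norm dominates the operator norm, so the last term tends to zero. ∎

Apply (13) successively to the operators $R_j=\mathsf D^{-s}U_{jT}\mathsf D^{-2}$, which are Hilbert–Schmidt in dimension two. Use $\ell_j=1+\int_{jT}^{(j+1)T}\|\nabla u\|_\infty$.

The increments of $\log\|R_j\|_{HS}^2$ are bounded in $L^2$. Given the past, their means are at most
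$$-2s\,\kappa_T(u_{jT})+Cs^2\,\mathbb E_{u_{jT}}\ell_0^2.$$
The martingale law of large numbers and the ergodic theorem give, almost surely,
$$\limsup_{j\to\infty}\frac1j\log\|R_j\|_{HS}^2\le-2s\int\kappa_T\,d\mu+Cs^2\,\mathbb E\ell_0^2.$$

The right side is negative for small $s$. Thus $\|U_{jT}\|_{H^2\to H^{-s}}$ decays exponentially at a deterministic rate. Interpolation with the $L^2$ isometry gives exponential decay from $H^1$ to $H^{-s/2}\subset H^{-1}$. Intermediate times cost a factor $e^{\ell_j}=e^{o(j)}$. This proves (d) for the stationary solution.

## 9. Arbitrary initial velocities, and walls

**Completion of (b)–(d).** Let $u'$ start from any point of $X$, and fix $\varepsilon>0$. Its law converges weakly to $\mu$ in $X$. So for large $n_0$ we can couple $u'_{n_0}$ with $u_0\sim\mu$ so that they are within the distance $\delta$ of Lemma 6 with probability at least $1-\varepsilon$.

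Restart time at $n_0$. By Lemma 6, with probability at least $1-3\varepsilon$ the solution $u'$ is asymptotic to a stationary solution $u$. The discarded initial part of the flow is an area-preserving diffeomorphism with bounded derivative. Let $\theta$ be the scalar at the restart. Then
$$\theta_t'=(\theta\circ\Psi_t^{-1})\circ(\varphi^t)^{-1},\qquad \nabla\varphi'^t=(\nabla\varphi^t\circ\Psi_t)\,\nabla\Psi_t.$$
We argue on the event that the pair is asymptotic.

For (b), $\theta\circ\Psi_t^{-1}$ converges in $L^2$ to a random mean-zero function. Approximate that function in probability by one taking finitely many mean-zero values. Since transport is an $L^2$ isometry, Section 6 gives $\|\theta_t'\|_{-1}\to0$ in probability on this event.

For (c), $|\Psi_t(x)-\Psi(x)|=O(e^{-(\kappa_0+1)t})$. By (10), $\nabla\varphi^t(\Psi_t(x))-\nabla\varphi^t(\Psi(x))\to0$. Also $\nabla\Psi_t(x)$ converges to an invertible matrix, and $\Psi$ preserves null sets. Hence the exponent of $\varphi'$ is $\lambda$ at a.e. $x$.

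For (d), the maps $\Psi_t^{-1}$ are uniformly Lipschitz on the torus. So $\|\theta\circ\Psi_t^{-1}\|_{H^1}\le K'\|\theta\|_{H^1}$, with $K'$ finite and independent of $\theta$ and $t$. Section 8 now applies.

Since $\varepsilon$ is arbitrary, (b), (c) and (d) follow.

**Proof of (e).** The mechanism is the wall effect observed in [G]. Near $\partial D$, the function $u\cdot\nabla d$ is $C^{1,1/4}$. It vanishes on $\partial D$ together with its gradient, because $u=0$ there and its normal derivative equals $\operatorname{div}u=0$. Therefore
$$|u\cdot\nabla d|\le C\|u\|_X\,d^{5/4}.$$

Along a trajectory near the wall, $d^{-1/4}$ thus changes at rate at most $C\|u\|_X$. If $\theta_0=1$ on $\{d<d_0\}$ with $d_0$ small, then $\theta_t=1$ on $\{d<\delta_t\}$, where
$$\delta_t=\Big(d_0^{-1/4}+C\int_0^t\|u\|_X\Big)^{-4}.$$
By Lemma 2 and (4), $\delta_t=e^{-o(t)}$. Testing $\theta_t$ against $(1-d/\delta_t)_+$ gives $\|\theta_t\|_{-1}\ge c\,\delta_t^{3/2}$. Since also $\|\theta_t\|_{-1}\le\|\theta_0\|_2$, part (e) follows. ∎
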